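# Unbounded ranks over global function fields: curves that are not base changes, and twists of a fixed curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every global function field, we construct elliptic curves of arbitrarily large rank that are not base changes from any proper subfield. This answers negatively, for every function field, a question arising from the boundedness heuristic of Park, Poonen, Voight and Wood. We also prove that every elliptic curve over a global function field of characteristic 2 or 3 has quadratic twists of arbitrarily large rank. In all other positive characteristics we prove this for supersingular curves and for curves with $j=0$ or $1728$.

## 1. Introduction

Throughout, $K$ is a global function field of characteristic $p$ with constant field $\mathbb F_q$. Ranks are Mordell–Weil ranks, and all results are unconditional.

### Curves that are not base changes

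The heuristic of Park, Poonen, Voight and Wood [PPVW] predicts that ranks of elliptic curves over $\mathbb Q$ are bounded. Applied naively, it predicts the same over $K$, where Tate–Shafarevich [TS] and Ulmer [U1] proved that ranks are unbounded. The explanation proposed in [PPVW, §12] and in Poonen's ICM survey [Po, §4.1] is that those curves of large rank are definable over proper subfields.

Accordingly, let $\mathscr E_K^\circ$ be the set of isomorphism classes of elliptic curves over $K$ that are not base changes from a proper subfield, and put
$$B_K^\circ=\limsup_{E\in\mathscr E_K^\circ}\operatorname{rk}E(K).$$
Poonen writes: "It is possible that $B_K^\circ<\infty$ for every global field $K$." The largest lower bound recorded in [Po] is 68, for certain number fields. It comes from specializing a curve of Shioda.

**Theorem 1.** *For every global function field $K$, we have $B_K^\circ=\infty$.*

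### Twists of a fixed curve

A second problem is whether ranks are bounded among the quadratic twists of one given curve. The previous results are as follows.

- Tate and Shafarevich [TS] found unbounded ranks for constant supersingular curves. See Elkies [El] for $p=2$.
- Ulmer [U2, Theorem 1.4] treats all supersingular curves defined over $\mathbb F_p$. He notes [U2, §10.6] that for a general supersingular curve over $\mathbb F_q$, his argument requires enlarging the constant field. The recent papers [BGST, Gu] also concern supersingular curves.
- Bouw, Diem and Scholten [BDS, DS] found ordinary isotrivial curves of large rank over $\overline{\mathbb F}_p(t)$. In their theorems, the curve being twisted and the field of definition of the points depend on the desired rank.

To our knowledge, no ordinary curve over a global function field was known to have quadratic twists of unbounded rank. In particular, no non-isotrivial example was known.

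**Theorem 2.** *Let $E$ be an elliptic curve over $K$. Suppose that one of the following holds:*

1. *$p=2$ or $p=3$;*
2. *$j(E)\in\{0,1728\}$, or $E$ is supersingular.*

*Then $E$ has quadratic twists of arbitrarily large rank over $K$.*

This settles the twist problem completely in characteristics 2 and 3. For $p\ge5$ we do not settle it for general ordinary curves. We make no claim about number fields.

### Method

We start from the key idea of Comeau-Lapointe, David, Lalín and Li [CDLL], which builds on Li [Li]. Pulling back a cyclic cover of $\mathbb P^1$ by a substitution $t\mapsto h(t)$ gives a new cyclic cover dominating the old one. Factors of the Jacobian therefore persist, and one example produces infinitely many. We extend this in two ways.

For Theorem 2, we regard $E$ as a constant curve over $K(t)$ and choose substitutions that increase the multiplicity of $E$ in the Jacobian. In Section 3, one substitution factors through many others at once. In Section 5, it creates new automorphisms of the cover. In characteristic 2, the covers of Section 3 are of the type used over finite fields by Gaudry–Hess–Smart [GHS] and in [BDS].

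For Theorem 1, substitution in a one-parameter family over $\mathbb F_q$ is not enough, since the result is defined over $\mathbb F_q(h)$. We substitute into families with two parameters. For odd $p$, the explicit points use the Frobenius trick of Ulmer [U3]. A one-parameter slice of our family is a curve of Pries and Ulmer [PU, §7].

## 2. Three standard lemmas

We write $E^\chi$ for the twist of $E$ by a Galois character $\chi$ with values in $\{\pm1\}$. Elliptic curves with the same invariant $j\ne0,1728$ are quadratic twists of each other. When we speak of Jacobians, affine equations stand for their smooth projective models.

**Lemma 2.1 (Néron specialization).** *Let $\mathcal E$ be an elliptic curve over $F=K(T_1,\dots,T_n)$. Then $\operatorname{rk}\mathcal E_\tau(K)\ge\operatorname{rk}\mathcal E(F)$ for a Zariski dense set of $\tau\in K^n$.*

*Proof.* The group $\Lambda=\mathcal E(F)$ is finitely generated. Fix a prime $\ell\neq p$ and representatives $P$ for $\Lambda/\ell\Lambda$, including $0$. By Hilbert irreducibility, for a dense set of $\tau$, each finite étale scheme $[\ell]^{-1}(P)$ has the same number of rational points before and after specialization. For such $\tau$, the group $\Lambda/\ell\Lambda$ injects into $\mathcal E_\tau(K)/\ell\mathcal E_\tau(K)$, and the two $\ell$-torsion groups have the same order. Now apply $\operatorname{rk}\Lambda=\dim\Lambda/\ell\Lambda-\dim\Lambda[\ell]$ to both groups. ∎

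**Lemma 2.2.** *A purely inseparable extension $F'/F$ changes neither the set of quadratic characters nor the rank of an elliptic curve over $F$.*

*Proof.* The absolute Galois groups agree. Multiplication by $p^n$ factors through the $n$-fold relative Frobenius, so it maps $E(F^{1/p^n})$ into $E(F)$. ∎

To prove Theorem 2 for $E$, it therefore suffices to find, for each $r$, a quadratic twist of rank at least $r$ over a purely inseparable extension of some $K(T_1,\dots,T_n)$.

For the third lemma, let $E$ be an elliptic curve over a field $k$. Let $C\to\mathbb P^1_k$ be a separable double cover, with $C$ smooth and geometrically connected. Write $J$ for its Jacobian and $\chi$ for its quadratic character.

Let $k'/k$ be finite Galois with group $\Gamma$, and let $G\subset\operatorname{Aut}(C_{k'})$ be a finite abelian $\Gamma$-stable subgroup. Decompose
$$M=\operatorname{Hom}_{k'}(J,E)\otimes\mathbb C=\bigoplus_{\psi\in\widehat G}M_\psi$$
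into $G$-eigenspaces. The group $\Gamma$ acts $\mathbb C$-linearly and permutes the summands.

**Lemma 2.3.** *The rank of $E^\chi(k(t))$ is at least the number of $\Gamma$-orbits of characters $\psi$ such that $M_\psi$ contains a nonzero vector fixed by the stabilizer of $\psi$.*

*Proof.* Summing such a vector over the cosets of the stabilizer gives a nonzero element of $M^\Gamma$ supported on the orbit of $\psi$. Hence $\operatorname{rk}\operatorname{Hom}_k(J,E)=\dim M^\Gamma$ is at least the number of these orbits.

Let $\iota$ be the involution of $C$. For $\phi\in\operatorname{Hom}_k(J,E)$, the map $P\mapsto\phi([P-\iota P])$ is an anti-invariant point of $E(k(C))$, and hence a point of $E^\chi(k(t))$. It induces $2\phi$ on $J$. So $\operatorname{Hom}_k(J,E)$ embeds in $E^\chi(k(t))$. ∎

## 3. Ordinary curves in characteristics 2 and 3

Let $p\in\{2,3\}$ and $j=j(E)\ne0$. Let $k$ be the perfect closure of $K$. We define a double cover $C_0$ of the $z$-line, of genus zero, and elliptic curves $E_c$ for $c\in\bar k^\times$.

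For $p=2$, put
$$C_0:\ w^2+w=1/z,\qquad E_c:\ y^2+xy=x^3+c^4,\qquad j(E_c)=c^{-4}.$$
For $p=3$, put
$$C_0:\ w^2=z^2-1/j,\qquad E_c:\ y^2=x^3+x^2-c^2/j,\qquad j(E_c)=j/c^2.$$

The pullback of $C_0$ under $z=(s^p-s)/c$ maps onto $E_c$, by
$$x=\frac{c(s+1)}s,\ \ y=xw+c^2\quad(p=2),\qquad\qquad x=s^2-1,\ \ y=cw\quad(p=3).\tag{3.1}$$
Indeed, in the first case $x+c^2/x=c/(s^2+s)=1/z$. In the second, $x^3+x^2=(s^3-s)^2=c^2z^2$. These maps reflect the known relation between Kloosterman sums and elliptic curves [KL].

After a quadratic twist over $k$, we may assume that $E=E_{c_0}$, where $c_0=j^{-1/4}$ if $p=2$ and $c_0=1$ if $p=3$. Call $c\in\bar k^\times$ *good* if $E_c$ is isogenous to $E$ over $k(c)$.

**Lemma 3.1.** *There are infinitely many good elements.*

*Proof.* Suppose first that $j$ is transcendental over $\mathbb F_p$. The Frobenius image $E^{(p^i)}$ equals $E_c$, with $c=c_0^{2^i}$ if $p=2$ and $c=j^{(1-3^i)/2}$ if $p=3$. These elements are distinct and good.

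Now suppose that $j$ is algebraic. Since $E$ is ordinary, $L=\operatorname{End}(E_{\bar k})\otimes\mathbb Q$ is an imaginary quadratic field in which $p$ splits. As $p\in\{2,3\}$, the only roots of unity in $L$ are $\pm1$.

For each prime $\ell$ inert in $L$, choose a curve over $\overline{\mathbb F}_p$ that is $\ell$-isogenous to $E$. These curves are pairwise non-isomorphic, because $E$ has no endomorphism of degree $\ell\ell'$ for distinct inert primes $\ell,\ell'$. Each is isomorphic to some $E_c$ with $c\in\overline{\mathbb F}_p^\times$. We show that every such $c$ is good.

Over $\mathbb F=\mathbb F_p(j,c)$, the Frobenius endomorphisms of $E$ and $E_c$ give elements of $L$ whose ratio is a root of unity. So their traces agree up to sign.

If $p=2$, every $E_c$ has the point $(c,c^2)$ of order $N=4$. If $p=3$, it has the point $(\beta,\beta)$ of order $N=3$, where $\beta^3=c^2/j$. For both of our curves these points are $\mathbb F$-rational. Both traces are therefore congruent to $|\mathbb F|+1$ modulo $N$. This is a unit modulo $N$, so it differs from its negative. The traces are thus equal, and Tate's isogeny theorem gives an isogeny over $\mathbb F$. ∎

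We next find one substitution that factors through $z=(s^p-s)/c$ for many values of $c$. It is essentially Ore's adjoint polynomial [Or].

Let $V\subset\bar k$ be a Galois-stable $\mathbb F_p$-subspace of finite dimension $n\ge1$. Write
$$\prod_{c\in V}(X-c)=\sum_{i=0}^n\mu_iX^{p^i}\in k[X],\qquad Z(t)=\sum_{i=0}^n\mu_i^{1/p^i}t^{p^{n-i}}\in k[t].$$
Since $\mu_0\ne0$ and $\mu_n=1$, the polynomial $Z$ is additive of degree $p^n$, with linear term $t$. For $c\in V$, put
$$y_i=c\,\mu_i^{1/p^i}t^{p^{n-i}},\qquad s_c(t)=-\sum_{i=1}^n\sum_{h=0}^{i-1}y_i^{p^h}\in k(c)[t].$$
Telescoping gives
$$s_c^p-s_c=\sum_{i=0}^n\bigl(y_i-y_i^{p^i}\bigr)=cZ(t)-t^{p^n}\sum_{i=0}^n\mu_ic^{p^i}=cZ(t).\tag{3.2}$$
The polynomial $s_c(t)$ is additive in both $c$ and $t$, and $c\mapsto s_c$ is Galois-equivariant.

**Proposition 3.2.** *Let $C$ be the pullback of $C_0$ under $z=Z(t)$, and let $\chi$ be its quadratic character. Then $\operatorname{rk}E^\chi(k(t))$ is at least the number of orbits of $\operatorname{Gal}(\bar k/k)\times\mathbb F_p^\times$ on the good elements of $V$.*

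*Proof.* The curve $C$ is geometrically connected, because $1/Z$ has simple poles when $p=2$, and $Z^2-1/j$ has simple zeros when $p=3$. The group $G=\ker Z$ acts on $C$ by translating $t$, with quotient $C_0$.

Use the notation of Lemma 2.3 with $k'=k(V,G)$. Since $C_0$ has genus zero, the trivial character does not occur in $M$.

By (3.2), $s_c$ restricts to a homomorphism $G\to\mathbb F_p$. Fix a primitive complex $p$th root of unity $\zeta$, and put $\psi_c(g)=\zeta^{s_c(g)}$. For $c\ne0$ we have $\deg s_c=p^{n-1}<|G|$, so $\psi_c\ne1$. Thus $c\mapsto\psi_c$ is a $\Gamma$-equivariant isomorphism $V\to\widehat G$.

Let $c\in V$ be good. Substitute $s=s_c(t)$ in (3.1), and compose with an isogeny $E_c\to E$. This gives a nonconstant map $C\to E$ that is defined over $k(c)$ and invariant under $\ker\psi_c$. Its class is a nonzero vector of
$$\bigoplus_{a\in\mathbb F_p^\times}M_{\psi_{ac}}$$
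fixed by $\operatorname{Gal}(k'/k(c))$. That group is the stabilizer of each $\psi_{ac}$, so it fixes each component of the vector. Some component is nonzero, and Lemma 2.3 applies. ∎

Any finite subset of $\bar k$ lies in some $V$, and all the orbits are finite. Lemma 3.1 and Proposition 3.2 therefore give twists of unbounded rank over $k(t)$. This proves Theorem 2(1) when $j\ne0$.

## 4. Supersingular curves in characteristics 2 and 3

Now let $j(E)=0$. We do not assume that $E$ is constant. Let $k$ be the perfect closure of $K(T_1,\dots,T_r)$. We use two standard facts: a smooth connected one-dimensional unipotent group over a perfect field is isomorphic to $\mathbb G_a$, and every $\mathbb G_a$-torsor over a field is trivial.

We will construct a nonconstant $z\in k(t)$, a quadratic twist $E'$ of $E$ defined over $K(z)$, and points $P_1,\dots,P_r\in E'(k(t))$ such that
$$P_i\text{ is algebraic over }K(z,T_i),\qquad T_i\text{ is algebraic over }K(z,P_i).\tag{4.1}$$
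Such points are independent. Indeed, a relation involving $P_i$ would make $P_i$, and hence $T_i$, algebraic over $K(z,T_h:h\ne i)$. But $z,T_1,\dots,T_r$ are algebraically independent over $K$.

**The case $p=3$.** Write $E:y^2=f(x)=x^3+a_4x+a_6$, with $a_4\neq0$. The equations
$$f(x_i)=T_i^2z\qquad(1\le i\le r)$$
define a torsor under the subgroup of $\mathbb G_a^{r+1}$ given by $x_i^3+a_4x_i=T_i^2z$.

This group is finite étale over the $z$-line. Over $\bar k$, its equations become $s_i^3-s_i=\alpha^{-3}T_i^2z$, where $\alpha^2=-a_4$ and $x_i=\alpha s_i$. The $T_i^2$ are linearly independent over $\mathbb F_3$, so the group is connected by Artin–Schreier theory.

The torsor is therefore an affine line, with function field $k(t)$. The points $P_i=(x_i,T_i)$ on $E':zy^2=f(x)$ satisfy (4.1).

**The case $p=2$.** Write $E:w^2+w=g(x)+a$, where $g(x)=cx^3+ex$ and $c\ne0$. Take $E':w^2+w=g(x)+g(z)$. Modulo elements of the form $h^2+h$,
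$$\begin{aligned}g(z+u)+g(z)&=cz^2u+czu^2+cu^3+eu\\&\equiv u^2\bigl(c^2z^4+cz+(c+T)^2u^4+e^4u^2+Tu\bigr).\end{aligned}$$
Here we replaced terms by their squares or fourth powers and added $(Tu^3)^2+Tu^3$.

The equations
$$(c+T_i)^2u_i^4+e^4u_i^2+T_iu_i=c^2z^4+cz\qquad(1\le i\le r)$$
define a subgroup of $\mathbb G_a^{r+1}$ that is finite étale over the $z$-line. Its identity component has function field $k(t)$, and $z$ is nonconstant on it.

By the congruence, $z+u_i$ is the $x$-coordinate of a point $P_i\in E'(k(t))$. Since $u_i\ne0$, the $i$th equation is a quadratic equation for $T_i$ over $K(z,u_i)$. So (4.1) holds.

This completes the proof of Theorem 2(1).

## 5. Proof of Theorem 2(2)

**Proposition 5.1.** *Let $p$ be odd, $p\nmid m$, and $d\in K^\times$. Suppose that $E/K$ receives a nonconstant map from $D:y^2=x^m+d$ over $K\overline{\mathbb F}_p$. Then $E$ has quadratic twists of unbounded rank over $K$.*

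This implies Theorem 2(2), where we may assume $p\ge5$. If $j=0$ or $1728$, then $E$ is itself such a curve $D$, with $m=3$ or $4$.

Any other supersingular curve is a quadratic twist of a constant one. For the constant curve, take $m=p+1$ and $d=1$. Then $D$ has positive genus and is a quotient of the Hermitian curve, so its Jacobian is geometrically isogenous to a power of a supersingular elliptic curve. All supersingular elliptic curves are isogenous over $\overline{\mathbb F}_p$.

*Proof of Proposition 5.1.* Choose $Q=p^n$ such that $m\mid Q-1$ and the map $D\to E$ is defined over $K\mathbb F_Q$. There are arbitrarily large such $Q$. Put
$$H(u)=1+(u^Q-u)^{Q-1}=\frac{u^{Q^2}-u}{u^Q-u}.$$
Its roots are simple and form the set $\mathbb F_{Q^2}\setminus\mathbb F_Q$.

Let $\theta^m=d$. Since $H$ is a polynomial in $u^{Q-1}$, the curve
$$C:\ w^2=d\,H(\theta t)$$
is defined over $K$. Use Lemma 2.3 with $k=K$ and $k'=K\mathbb F_Q(\theta)$, so that $|\Gamma|\le mn$. Over $k'$, put $u=\theta t$. The substitution $x=\theta(u^Q-u)^{(Q-1)/m}$, $y=w$ maps $C$ onto $D$. Hence $M\ne0$.

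The homogenization of $H$ is the Dickson invariant
$$\frac{X^{Q^2}Y-XY^{Q^2}}{X^QY-XY^Q},$$
of even degree. An element of $\mathrm{GL}_2(\mathbb F_Q)$ multiplies both numerator and denominator by its determinant. Thus $\mathrm{GL}_2(\mathbb F_Q)$ acts on $C_{k'}$. Let $G$ be its upper unipotent subgroup. It consists of the translations of $t$ by $\theta^{-1}\mathbb F_Q$, and it is $\Gamma$-stable.

We claim that $M_\psi\neq0$ for every nontrivial $\psi\in\widehat G$. Put $S=\mathrm{SL}_2(\mathbb F_Q)$. The cover $C\to\mathbb P^1/S$ is branched at no more than two points, namely the images of the orbits $\mathbb P^1(\mathbb F_Q)$ and $\mathbb F_{Q^2}\setminus\mathbb F_Q$. The intermediate cover $C/S\to\mathbb P^1/S$ has degree at most 2, so $C/S$ has genus zero. Therefore $M^S=0$.

The conjugates of $G$ generate $S$, so $G$ acts nontrivially on $M$. The diagonal torus of $\mathrm{GL}_2(\mathbb F_Q)$ permutes the nontrivial characters of $G$ transitively. This proves the claim.

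Suppose that $\gamma\in\Gamma$ fixes more than $\sqrt Q$ elements of $\theta^{-1}\mathbb F_Q$. Taking ratios, we see that it fixes more than $\sqrt Q$ elements of $\mathbb F_Q$. It then fixes all of $\mathbb F_Q$, and also $\theta$, so $\gamma=1$.

An automorphism of a finite abelian group has as many fixed points on the dual as on the group. So at least $Q-|\Gamma|\sqrt Q$ nontrivial characters have trivial stabilizer. Lemma 2.3 gives a twist over $K(t)$ of rank at least $Q/(mn)-\sqrt Q$, which tends to infinity. Now apply Lemma 2.1. ∎

## 6. Proof of Theorem 1 for $p=2$

Fix $r$, and choose $j\in K\setminus K^2$. Then $K/\mathbb F_2(j)$ is finite and separable.

Section 3 gives a polynomial $Z$ such that the twist of $y^2+xy=x^3+1/j$ by $w^2+w=1/Z(t)$ has rank at least $r$ over $k(t)$. For large $N$ we can write $Z(t)^{2^N}=Z_1(t^{2^N})$, where $Z_1\in K[t]$ is additive with linear term $t$. The elements $1/Z$ and $1/Z^{2^N}$ define the same character. Applying Lemma 2.2 to $k(t)/K(t^{2^N})$ and renaming the variable, we find that
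$$\mathcal E_t:\ y^2+xy=x^3+\frac{x^2}{Z_1(t)}+\frac1j$$
has rank at least $r$ over $K(t)$.

Choose a place of $\mathbb F_2(j)$ that splits completely in $K$, into places $\mathfrak p_1,\dots,\mathfrak p_h$ at which $j$ and all nonzero coefficients of $Z_1$ are units. Choose $\pi\in K$ with valuation $1$ at $\mathfrak p_1$ and $-1$ at the other $\mathfrak p_i$.

Let $R\in\mathbb F_2(T)$ be a ratio of two distinct irreducible polynomials of the same degree. Take this degree so large that neither has a root in the residue fields of the $\mathfrak p_i$. Then $R(\tau)$ is a unit at every $\mathfrak p_i$, for every $\tau\in K$.

Apply Lemma 2.1 after the substitution $t=\pi R(T)$. We obtain $t_0\in K$, with the same valuations as $\pi$ at the $\mathfrak p_i$, such that $E=\mathcal E_{t_0}$ has rank at least $r$.

At $\mathfrak p_1$, the function $1/Z_1(t_0)$ has a simple pole. So $E$ is a ramified quadratic twist of a curve with good reduction, and it has bad reduction there. At every other $\mathfrak p_i$, the equation is integral with unit discriminant, so $E$ has good reduction.

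Suppose that $E$ is a base change from $K_0\subsetneq K$. Then $j\in K_0$. The place of $K_0$ below $\mathfrak p_1$ splits completely in $K$, so it also lies below some $\mathfrak p_i$ with $i\ne1$. The three completions coincide, so $E$ has the same reduction type at $\mathfrak p_1$ and $\mathfrak p_i$. This is a contradiction. Hence $E\in\mathscr E_K^\circ$. ∎

## 7. Proof of Theorem 1 for odd $p$

### A two-parameter family

Let $Q=q^n$ with $n\ge2$ even. Then $m=(Q+1)/2$ is odd and greater than 1. For parameters $b$ and $\delta$, put $u=b+\sqrt\delta$ and $v=b-\sqrt\delta$, and define
$$\begin{aligned}A&=(u^Q-u)(v^Q-v)=(b^Q-b)^2-\delta(\delta^{m-1}-1)^2,\\ B&=(u^Q-v)(v^Q-u)=(b^Q-b)^2-\delta(\delta^{m-1}+1)^2.\end{aligned}$$
Then
$$A-B=4\delta^m,\qquad A=\prod_{a\in\mathbb F_Q}F_a,\quad\text{where }F_a=(b-a)^2-\delta.$$
Our curve is
$$E_{b,\delta}:\ Y^2=X(X-A)(X-B),\qquad j=256\,\frac{(A^2-AB+B^2)^3}{A^2B^2(A-B)^2}.$$

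Put $X_0=uv\,(1+(uv)^{m-1})^2=uv+2(uv)^m+(uv)^Q$. Direct expansion gives
$$X_0-A=uv\,(u^{m-1}+v^{m-1})^2,\qquad X_0-B=(u^m+v^m)^2.$$
Thus $(X_0,Y_0)$ lies on $E_{b,\delta}$, where
$$Y_0=uv\,(1+(uv)^{m-1})(u^{m-1}+v^{m-1})(u^m+v^m).$$
Both coordinates are symmetric in $u$ and $v$, so they lie in $\mathbb F_p[b,\delta]$.

For $a\in\mathbb F_Q$, the substitution $b\mapsto b-a$ preserves $A$ and $B$. It produces a point $P_a$ with
$$X(P_a)=F_a\,(1+F_a^{m-1})^2.\tag{7.1}$$

### Only finitely many subfields can occur

Fix a place $\infty$ of $K$, and let $\mathcal O$ be the ring of functions regular away from it. Choose distinct primes $\mathfrak p_1,\mathfrak p_2$ of $\mathcal O$ with $|\mathcal O/\mathfrak p_1|>Q$. Fix $\delta\in\mathcal O$ with a simple zero at both. We consider $b\in\mathcal O$ satisfying
$$b^Q\not\equiv b\pmod{\mathfrak p_1},\qquad b\equiv0\pmod{\mathfrak p_2}.\tag{7.2}$$
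Then $A$ and $B$ are units at $\mathfrak p_1$, and $A\ne B$. So $E_{b,\delta}$ is an elliptic curve.

Put $N=6m\dim_{\mathbb F_p}(\mathcal O/\delta\mathcal O)$. This number does not depend on $b$.

**Lemma 7.1.** *Suppose that (7.2) holds and that $E_{b,\delta}$ is the base change of a curve $E_0$ over a subfield $K_0$. Then $K/K_0$ is separable of degree at most $N$.*

*Proof.* The invariant $j\in K_0$ has a pole of order $2m=Q+1$ at $\mathfrak p_1$. So $j\notin K^p$, and $K/K_0$ is finite and separable.

Let $K_1=K_0(E_0[2])\subset K$, so that $[K_1:K_0]\le6$. Over $K_1$, write $E_0:y^2=x(x-A_1)(x-B_1)$. We may label the roots so that $(A,B)=\rho^2(A_1,B_1)$ for some $\rho\in K^\times$. Then $K_1$ contains both
$$\lambda=\frac A{A-B}=\frac A{4\delta^m}\qquad\text{and}\qquad d=A_1-B_1.$$
Since $m$ is odd, $d\in\delta K^{\times2}$.

By (7.2), $A$ has valuation 0 at $\mathfrak p_1$ and valuation 1 at $\mathfrak p_2$. Hence
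$$\operatorname{ord}_{\mathfrak p_1}\lambda=-m\ \text{ is odd},\qquad\operatorname{ord}_{\mathfrak p_2}\lambda=1-m\ \text{ is even}.$$

Suppose that $\mathfrak p_1$ and $\mathfrak p_2$ lie above the same place $\mathfrak q$ of $K_1$. The first equality shows that $\operatorname{ord}_{\mathfrak q}\lambda$ is odd. Since $\operatorname{ord}_{\mathfrak p_2}d$ is odd, the ramification index $e(\mathfrak p_2/\mathfrak q)$ is odd. These two facts contradict the second equality.

So $\lambda$ has at least two poles in $K_1$. Choose one, $\mathfrak q$, that does not lie below $\infty$. Every place $\mathfrak p$ of $K$ above $\mathfrak q$ is a prime of $\mathcal O$, and
$$e(\mathfrak p/\mathfrak q)\le-\operatorname{ord}_{\mathfrak p}\lambda\le m\operatorname{ord}_{\mathfrak p}\delta,\qquad f(\mathfrak p/\mathfrak q)\le[\mathcal O/\mathfrak p:\mathbb F_p].$$
Summing $ef$ over these places gives $[K:K_1]\le m\dim_{\mathbb F_p}(\mathcal O/\delta\mathcal O)$. ∎

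**Lemma 7.2.** *There are only finitely many subfields $K_0\subset K$ with $K/K_0$ separable of degree at most $N$.*

*Proof.* Let $g$ be the genus of $K$. The field $K_0$ has genus at most $g$, and it has a divisor of degree one by F. K. Schmidt's theorem. By Riemann–Roch, it contains a nonconstant function of degree at most $g+1$. A nonconstant function $x\in K_0$ of minimal degree is not a $p$th power, so it is separating.

Now $[K:\mathbb F_q(x)]\le N(g+1)$, which leaves finitely many possibilities for $x\in K$. For each of them, the finite separable extension $K/\mathbb F_p(x)$ has finitely many intermediate fields. ∎

### Choosing $b$

Put $K'=K\mathbb F_Q$. Call a prime $\mathfrak p$ of $\mathcal O$ *admissible* if:

- it splits completely in $K'(\sqrt\delta)$;
- the residue of $\delta$ at $\mathfrak p$ is not in $\mathbb F_Q$;
- $|\mathcal O/\mathfrak p|>4Q$.

The last two conditions exclude only finitely many primes, among them $\mathfrak p_1$ and $\mathfrak p_2$.

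For each admissible prime, fix an embedding $K'(\sqrt\delta)\subset K_{\mathfrak p}$ and a uniformizer $\pi_{\mathfrak p}$. We use two kinds of congruence condition on $b$.

**Type $a$**, for $a\in\mathbb F_Q$. Require $b\equiv a+\sqrt\delta+\pi_{\mathfrak p}\pmod{\mathfrak p^2}$. Then $F_a$ has valuation 1. For $a'\ne a$, the element $F_{a'}\equiv(a-a')(a-a'+2\sqrt\delta)\pmod{\mathfrak p}$ is a unit. So $A$ has valuation 1, $B$ is a unit, and $j$ has a pole at $\mathfrak p$.

**Regular type.** Require $AB\not\equiv0\pmod{\mathfrak p}$. This is possible because $AB$ is monic of degree $4Q$ in $b$. Then $j$ is regular at $\mathfrak p$.

By the Chinese remainder theorem, we can choose $b\in\mathcal O$ satisfying (7.2) and the following finitely many conditions, imposed at pairwise distinct admissible primes.

1. For each orbit $o$ of $a\mapsto a^q$ on $\mathbb F_Q$, choose $a\in o$ and impose type $a$ at a prime $\mathfrak p_o$.
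2. For each proper subfield $K_0$ in Lemma 7.2, choose two admissible primes above one place of $K_0$. Impose type $0$ at one and regular type at the other. Such pairs exist because infinitely many places of $K_0$ split completely in the finite separable extension $K'(\sqrt\delta)$.

Let $E=E_{b,\delta}$.

**The curve is not a base change.** For each proper $K_0$ in Lemma 7.2, the function $j(E)$ has a pole at one prime and is regular at another prime above the same place of $K_0$. So $j(E)\notin K_0$. By Lemma 7.1, $E\in\mathscr E_K^\circ$.

**The curve has large rank.** The group $\operatorname{Gal}(K'/K)$ permutes the points $P_a\in E(K')$ through its action on $\mathbb F_Q$. Hence
$$P_o=\sum_{a\in o}P_a\in E(K).$$
Each $F_a$ is conjugate to a function with a simple zero, so it is nonconstant. In particular, $X(P_a)\ne0$.

The 2-descent homomorphism $E(K')\to K'^\times/K'^{\times2}$ sends a point with $X\ne0$ to the class of $X$ [Si, Proposition X.1.4]. By (7.1), it sends $P_o$ to $\prod_{a\in o}F_a$. This product has valuation 1 at $\mathfrak p_o$, and valuation 0 at $\mathfrak p_{o'}$ for $o'\neq o$.

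So $E(K)$ surjects onto $(\mathbb Z/2)^s$, where $s\ge Q/n$ is the number of orbits. Since $\dim_{\mathbb F_2}E(K)[2]=2$,
$$\operatorname{rk}E(K)\ge\frac{q^n}{n}-2.$$
Letting $n\to\infty$ through even integers completes the proof of Theorem 1. ∎
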